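\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\h}{\mathfrak h}
\newcommand{\gM}{\mathfrak M}
\newcommand{\ko}{\mathcal O}
\newcommand{\kq}{\mathcal Q}
\newcommand{\kt}{\mathcal T}
\newcommand{\kx}{\mathcal X}
\newcommand{\ky}{\mathcal Y}
\newcommand{\NS}{{\rm NS}}
\newcommand{\Mon}{{\rm Mon}}
\newcommand{\DM}{{\rm DM}}
\newcommand{\Db}{{\rm D}^{\rm b}}
\newcommand{\an}{{\rm an}}

\begin{document}

\title[Motives in brilliant families]{Motives in brilliant families: Brauer lines, Lagrangian fibrations, and a motivic Torelli theorem}
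\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
We prove that the Chow motive of a hyperk\"ahler manifold with a Lagrangian fibration is constant, as a Frobenius algebra, on the Noether--Lefschetz locus of its Brauer family. Chains of Brauer families can then take the place of twistor paths. This yields a motivic global Torelli theorem in every deformation type: between two deformation equivalent projective hyperk\"ahler manifolds with Lagrangian fibrations, every rational Hodge isometry of the transcendental lattices lifts to a multiplicative isomorphism of Chow motives. We give applications to Orlov's conjecture and to the conjectures of Beauville and Voisin.
\end{abstract}

\maketitle

This note is about the extent to which the period of a hyperk\"ahler manifold determines its algebraic cycles. For projective K3 surfaces, a rational Hodge isometry is algebraic by Buskin \cite{Bu}, it lifts to Chow motives by Huybrechts \cite{HuyMot}, and the lift can be made multiplicative by Fu and Vial \cite{FV}. We prove the same for hyperk\"ahler manifolds of any dimension and any deformation type that carry a Lagrangian fibration.

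Our point of departure is \cite{HuyBr}. There Huybrechts compares three kinds of brilliant deformations of a K3 surface: the twistor, Brauer, and Dwork families. The Brauer family is the one along which the behaviour of algebraic classes has a geometric explanation, by means of twisted universal sheaves. We give a different explanation, which uses no sheaves and is therefore available in all dimensions.

Chow groups and motives have rational coefficients. For a projective hyperk\"ahler manifold $X$ of dimension $2n$ with symplectic form $\sigma$, we write $H^2(X,\QQ)=\NS(X)\oplus T(X)$ for the decomposition into the rational N\'eron--Severi and transcendental lattices, and $(~.~)$ for the Beauville--Bogomolov form. A \emph{Frobenius isomorphism} is an isomorphism of Chow motives
$$\varphi\colon \h(X)\xrightarrow{\ \sim\ }\h(X')$$
that is compatible with the multiplication given by the small diagonal, preserves the degree of zero-cycles, and sends ${\rm c}_i(X)$ to ${\rm c}_i(X')$ for all $i$. Such a $\varphi$ identifies the Chow rings of $X^k$ and $X'^k$ for all $k$.

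\subsection{} A \emph{Lagrangian fibration} is a surjective morphism $\pi\colon X\to\PP^n$ with connected fibres. Its class $f=\pi^\ast{\rm c}_1(\ko(1))$ is isotropic. Regluing $X$ over $\PP^n$ by translations produces the twists $X_\alpha$, indexed by the analytic Tate--\v{S}afarevi\v{c} group $\Sha(X)$. The identity component of $\Sha(X)$ gives the \emph{Brauer family} $\kx\to\CC$, whose fibre $\kx_t$ has period $\sigma+tf$. All this is recalled in \S\ref{sec:Brauer}.

\begin{thm}\label{thm:twist}
Let $X\to\PP^n$ be a Lagrangian fibration of a projective hyperk\"ahler manifold.

{\rm (i)} If $\alpha\in\Sha(X)$ is torsion and $X_\alpha$ is projective, then there is a Frobenius isomorphism $\h(X)\simeq\h(X_\alpha)$.

{\rm (ii)} The projective fibres of the Brauer family are the $\kx_t$ with $t=(\sigma.a)$, $a\in T(X)$. For each of them there is a Frobenius isomorphism $\h(X)\simeq \h(\kx_t)$ that acts on $T(X)$ by $x\mapsto x+(x.a)f$.
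\end{thm}

The description of the projective fibres is essentially known, cf.\ \cite{MarkLag,AR,HuyBr}, and Bai \cite{Bai} compares the cohomology of projective twists. The new assertion is the one about Chow motives. Nothing is assumed about the singular fibres of $\pi$ or about sections.

\subsection{} We call $X$ \emph{fibred} if it is birational to a hyperk\"ahler manifold with a Lagrangian fibration. If $X$ is of one of the known deformation types (${\rm K3}^{[n]}$, generalized Kummer, OG6, OG10), then $X$ is fibred if and only if $\NS(X)$ contains a non-zero isotropic class \cite{MatIso,MR,MO}. This holds, for example, when $\rho(X)\geq5$. The SYZ conjecture asserts the same equivalence for all types, but we do not use it.

\begin{thm}\label{thm:main}
Let $X$ and $X'$ be deformation equivalent, fibred, projective hyperk\"ahler manifolds. Then every Hodge isometry $T(X)\simeq T(X')$ is induced by a Frobenius isomorphism $\h(X)\simeq\h(X')$. Conversely, every Frobenius isomorphism induces a Hodge isometry $T(X)\simeq T(X')$.
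\end{thm}

In higher dimensions, the closest earlier results concern the ${\rm K3}^{[n]}$-type. Markman \cite{MarkIso} showed that rational Hodge isometries are algebraic in that case. Maulik, Shen, and Yin \cite{MSY} obtain multiplicative isomorphisms of homological motives, and lift them to Chow motives for certain moduli spaces of sheaves assuming the Franchetta conjecture. These works need no fibration. However, they rest on hyperholomorphic bundles that are specific to Hilbert schemes, and on deformations along twistor lines, which do not keep track of rational equivalence.

\subsection{} Fu and Vial \cite{FV} proposed a multiplicative form of Orlov's conjecture for derived equivalent hyperk\"ahler manifolds. We obtain the following case.

\begin{cor}\label{cor:Orlov}
Let $X$ and $X'$ be projective hyperk\"ahler manifolds of the same known deformation type, and assume that $\NS(X)$ contains a non-zero isotropic class. If $\Db(X)\simeq\Db(X')$, then there is a Frobenius isomorphism $\h(X)\simeq\h(X')$. The same holds in any deformation type with $n$ or $b_2$ odd, provided both manifolds are fibred.
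\end{cor}

The theorem also transports results from the standard examples to all fibred manifolds of their type.

\begin{cor}\label{cor:known}
Let $X$ be a projective hyperk\"ahler manifold with a non-zero isotropic class in $\NS(X)$.

{\rm (i)} If $X$ is of generalized Kummer type, resp.\ of ${\rm K3}^{[n]}$-type, then $\h(X)$ is Frobenius isomorphic to the motive of a generalized Kummer variety $K_n(A)$, resp.\ of a Hilbert scheme $S^{[n]}$. In particular, $X$ has a multiplicative Chow--K\"unneth decomposition.

{\rm (ii)} If $X$ is of generalized Kummer type, then the Beauville--Voisin conjecture holds: the subring of ${\rm CH}^\ast(X)$ generated by divisors and Chern classes injects into cohomology.

{\rm (iii)} If $X$ is of type {\rm OG10}, then $\h(X)$ is a direct summand of a sum of Tate twists of the motives $\h(Y^k)$ for some smooth cubic fourfold $Y$.
\end{cor}

\subsection{} There are two steps. First, a group scheme $P$ with connected fibres acts on $X$ over $\PP^n$, and a torsion twist of $X$ has the same quotient by $P[m]$ as $X$. This quotient is a non-separated stack, and the quotient map is usually not finite. Nevertheless, it has the same motive as $X$. Second, we show that every Hodge isometry is a product of moves along Brauer families and of birational maps. All manifolds in this chain are projective.

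The fibration is essential in both steps, and we prove nothing when $\NS(X)$ is anisotropic. Also, the method produces only isometries. It does not settle the Hodge conjecture for squares of K3 surfaces with real multiplication, which is one of the questions behind \cite{HuyBr}.

\section{Torsion twists and their motives}\label{sec:twists}
Symplectic geometry plays no role in this section.

\subsection{} Let $\DM$ be the stable $\infty$-category of \'etale motives over $\CC$ with rational coefficients. The opposite of the category of Chow motives is a full tensor subcategory of its homotopy category, with $\h(X)$ corresponding to $M(X)$ \cite{Voe}. Motivic and Betti cohomology are representable in $\DM$.

By construction, $M$ extends to a symmetric monoidal, colimit preserving functor on hypercomplete \'etale sheaves of spaces on smooth $\CC$-schemes. Thus, a smooth algebraic stack $\ky$, separated or not, has a motive, cf.\ \cite{HP}. The diagonal makes it a coalgebra. If $Y\to\ky$ is a smooth atlas with \v{C}ech nerve $Y_\bullet$, then $M(\ky)={\rm colim}\,M(Y_\bullet)$.

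The essential input is a theorem of Ancona, Huber, and Pepin Lehalleur \cite[Thm.\ 3.3]{AHP}. Let $Y$ be noetherian of finite dimension, and let $G\to Y$ be a smooth commutative group scheme of finite type with connected fibres. Then the relative motive has a decomposition
$$M_Y(G)\simeq\bigoplus\nolimits_k {\rm Sym}^k M_1(G/Y),$$
natural in $G$, where $M_1(G/Y)$ is the motive defined by the sheaf $G\otimes\QQ$. Multiplication by $m\geq1$ acts on the $k$-th summand by $m^k$. If $Y$ is smooth over $\CC$, we can apply the left adjoint of pull-back along $Y\to{\rm Spec}\,\CC$ and find that
\begin{equation}\label{eqn:AHP}
M([m])\colon M(G)\to M(G)\ \text{ is an isomorphism in }\DM.
\end{equation}

\subsection{} Let $B$ be a variety and let $P\to B$ be a smooth, separated, commutative group scheme of finite type with connected fibres. Then $[m]\colon P\to P$ is \'etale and surjective. Its kernel $K=P[m]$ is \'etale over $B$, but in general not finite.

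\begin{prop}\label{prop:quot}
Let $X$ be a smooth variety with a morphism to $B$ and an action of $P$ over $B$. Then the quotient map $q\colon X\to \kq=[X/K]$ induces an isomorphism $M(X)\simeq M(\kq)$.
\end{prop}

\begin{proof}
Both $X$ and $\kq$ map to the stack $\ky=[X/P]$. The first is a torsor over $\ky$ under $P$, and the second is the induced torsor under $P/K$. We identify $P/K$ with $P$ by means of $[m]$.

The \v{C}ech nerve of the atlas $X\to\ky$ has terms $Y_k=P\times_B\dots\times_BP\times_BX$, which are smooth over $\CC$. Both torsors become trivial over $Y_k$, and the base change $X\times_\ky Y_k\to\kq\times_\ky Y_k$ of $q$ is
$$[m]\colon P\times_BY_k\to P\times_BY_k.$$
By (\ref{eqn:AHP}), it induces an isomorphism of motives for every $k$. The simplicial schemes $X\times_\ky Y_\bullet$ and $\kq\times_\ky Y_\bullet$ are \v{C}ech nerves of smooth atlases of $X$ and $\kq$. Passing to the colimit proves the claim.
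\end{proof}

Now let $\kt$ be a $K$-torsor on $B$ for the \'etale topology. The \emph{twist} of $X$ is the algebraic space $X'=(X\times_B\kt)/K$, where $K$ acts antidiagonally. It is isomorphic to $X$ \'etale locally over $B$. Since $P$ is commutative, it acts on $X'$, and
\begin{equation}\label{eqn:samequot}
[X'/K]\simeq[(X\times_B\kt)/(K\times_BK)]\simeq[X/K]\times_B[\kt/K]\simeq\kq.
\end{equation}
Let $q'\colon X'\to\kq$ be the resulting map.

\begin{prop}\label{prop:twist}
Assume that $X$ and $X'$ are smooth projective varieties. Then there is an isomorphism of algebra objects $\varphi\colon\h(X)\simeq\h(X')$ with the following properties.

{\rm (i)} $\varphi({\rm c}_i(X))={\rm c}_i(X')$ for all $i$.

{\rm (ii)} Let $U\subset B$ be an open set over which $K$ is finite and acts freely on $X_U$. If $x\in H^\ast(X,\CC)$ restricts to $q^\ast y$ for some $y\in H^\ast(X_U/K,\CC)$, then $\varphi(x)|_{X'_U}=q'^\ast y$.
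\end{prop}

\begin{proof}
By Proposition \ref{prop:quot}, applied to $X$ and to $X'$, both $M(q)$ and $M(q')$ are isomorphisms. They respect the diagonals. Hence $M(q)^{-1}\circ M(q')$ is an isomorphism of coalgebras, and it corresponds to an isomorphism of algebras $\varphi\colon\h(X)\to\h(X')$. On motivic and Betti cohomology, $\varphi=q'^\ast\circ(q^\ast)^{-1}$.

The maps $q$ and $q'$ are \'etale, so the tangent bundles of $X$ and $X'$ are pulled back from that of $\kq$. Chern classes are pulled back from the universal classes on $B{\rm GL}_{\dim X}$. This proves (i).

For (ii), write $x=q^\ast z$ with $z\in H^\ast(\kq,\CC)$. Over $U$, the map $q$ is a finite \'etale cover of the variety $X_U/K$, so pull-back is injective on cohomology. Thus $z$ restricts to $y$, and $\varphi(x)=q'^\ast z$ restricts to $q'^\ast y$.
\end{proof}

\section{Brauer families of Lagrangian fibrations}\label{sec:Brauer}
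Let $\pi\colon X\to B=\PP^n$ be a Lagrangian fibration of a projective hyperk\"ahler manifold, and let $B^\circ\subset B$ be the locus over which $\pi$ is smooth. By Matsushita \cite{MatEq,MatDir}, every component of every fibre is Lagrangian, $\pi$ is flat, and $R^1\pi_\ast\ko_X\simeq\Omega_B$.

\subsection{} The relative automorphisms of $X$ form a separated group scheme $G\to B$, which is open in the relative Hilbert scheme of $X\times_BX$. Over $B^\circ$, its identity component is an abelian scheme $P^\circ$, under which $X_{B^\circ}$ is a torsor.

For a local $(1,0)$-form $\xi$ on $B$, define a vector field $v_\xi$ by $\sigma(v_\xi,\ )=\pi^\ast\xi$. It is vertical, and we write $\exp(\xi)$ for its flow at time one. This defines a holomorphic homomorphism $\exp\colon T^\ast B\to G^\an$ over $B$, with image $P^\circ$ over $B^\circ$. By Cartan's formula,
\begin{equation}\label{eqn:Cartan}
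\exp(\xi)^\ast\sigma=\sigma+\pi^\ast d\xi,
\end{equation}
also when $\xi$ is only smooth.

Versions of the next statement can be found in \cite{AF,AR,Kim}. We include a proof, because we need an algebraic group scheme with no hypothesis on the fibres.

\begin{lem}\label{lem:P}
The sheaf $\Gamma=\ker(\exp)\subset\Omega_B$ is represented by a closed submanifold of $T^\ast B$ that is \'etale over $B$. The quotient $T^\ast B/\Gamma$ is the analytification of a smooth, separated, commutative group scheme $P\to B$ of finite type with connected fibres, which acts algebraically on $X$.
\end{lem}

\begin{proof}
We first check that $\exp$ is an immersion on each fibre $T_b^\ast B$. Otherwise, there are local coordinates $z_1,\dots,z_n$ centred at $b$ such that $v_{dz_1}$ vanishes on the scheme $X_b$, that is, $\pi^\ast dz_1\in\mathfrak m_b\cdot\Omega_X$. Restrict $\pi$ to an $n$-dimensional slice that meets $X_b$ in an isolated point. The Jacobian determinant of this finite map germ then lies in the ideal generated by $\mathfrak m_b$. This is impossible, since in characteristic zero the Jacobian generates the socle of the local algebra.

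Consequently, the closed subspace $Z=\exp^{-1}({\rm id})\subset T^\ast B$ is unramified over $B$, so it embeds locally into $B$. The points where $Z\to B$ is a local isomorphism are exactly those where $Z$ has dimension $n$. They form a closed subgroup, which represents $\Gamma$. Thus $A=T^\ast B/\Gamma$ is a Hausdorff complex manifold.

Let $\tilde P$ be the normalization of the closure of $P^\circ$ in $G$, a quasi-projective variety. The map $A\to G^\an$ lifts to $A\to\tilde P^\an$. The lift has discrete fibres and is an isomorphism over $B^\circ$. Since $\tilde P$ is normal, it is an open embedding. In particular, the zero section lies in the locus $\tilde P^{\rm sm}$ where $\tilde P\to B$ is smooth.

Let $P\subset\tilde P^{\rm sm}$ be the union of the connected components of the fibres that meet the zero section. It is Zariski open by \cite[15.6.5]{EGA}. Translations by local sections of $T^\ast B$ act on $\tilde P^{\rm sm}$, and all stabilizers in $T_b^\ast B$ are discrete. Hence all orbits in the $n$-dimensional manifold $\tilde P^{\rm sm}_b$ are open, and therefore closed. As $A_b$ is one of them, $P^\an=A$.

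Finally, $P\times_BP$ is smooth and irreducible, so the algebraic product map $P\times_BP\to G$ lifts to $\tilde P$. The lift takes values in $P$, because this holds analytically. The same applies to the inverse. The homomorphism $P\to G$ defines the action.
\end{proof}

\subsection{} We set $\Sha(X)=H^1(B^\an,\Omega_B/\Gamma)$. A cocycle representing $\alpha\in\Sha(X)$ reglues the open sets $\pi^{-1}(U_i)$ to a compact complex manifold $X_\alpha\to B$.

\begin{lem}\label{lem:alg}
If $m\alpha=0$, then $X_\alpha$ is the analytification of the twist $X'$ of $X$ by a $P[m]$-torsor. The form $\sigma$ is invariant under $P[m]$, so it glues to a symplectic form $\sigma'$ on $X'$.
\end{lem}

\begin{proof}
The sequence $0\to K\to P\to P\to0$, with $K=P[m]$, is exact in the analytic topology. So $\alpha$ comes from $H^1(B^\an,K)$. The sheaf $K$ is constructible, and this group equals $H^1_{\text{\'et}}(B,K)$ by Artin's comparison theorem.

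A local section of $K$ is of the form $\exp(\xi)$ with $\exp(m\xi)={\rm id}$. Applying (\ref{eqn:Cartan}) to $m\xi$ gives $d\xi=0$, and so $\exp(\xi)$ preserves $\sigma$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:twist}} (i).
The proper algebraic space $X'$ has a projective analytification, so it is a projective variety. Let $\varphi$ be the isomorphism of Proposition \ref{prop:twist}. It remains to show that $\varphi$ preserves degrees.

Over $B^\circ$, the forms $\sigma$ and $\sigma'$ are pulled back from one form on $X_{B^\circ}/K$. Hence $\varphi(\sigma)$ and $\sigma'$ have the same class on $X'_{B^\circ}$. Both are of type $(2,0)$, and holomorphic forms inject into the cohomology of any dense Zariski open set \cite{Del}. Therefore
\begin{equation}\label{eqn:sigma}
\varphi(\sigma)=\sigma'.
\end{equation}
As $\varphi$ is a ring isomorphism defined over $\QQ$, it sends $(\sigma\bar\sigma)^n$ to $(\sigma'\bar\sigma')^n$. These two volume forms have the same integral, because $X_{B^\circ}$ and $X'_{B^\circ}$ are covers of $X_{B^\circ}/K$ of the same degree.\qed

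\subsection{} We recall the Brauer family, following Markman \cite{MarkLag}, Verbitsky \cite{VerbDeg}, and Abasheva--Rogov \cite{AR}. Represent ${\rm c}_1(\ko(1))\in H^1(B,\Omega_B)$ by a cocycle $\xi_{ij}$ of closed holomorphic forms. Write $\xi_{ij}=\theta_j-\theta_i$ with smooth $(1,0)$-forms $\theta_i$, normalized such that the global form $\omega=d\theta_i$ has class ${\rm c}_1(\ko(1))$. Gluing with $\exp(t\xi_{ij})$ defines a smooth proper family $\kx\to\CC$. Its fibre $\kx_t$ is the twist by the image $\alpha_t$ of $t$ under $\CC\simeq H^1(B,\Omega_B)\to\Sha(X)$.

By (\ref{eqn:Cartan}), $\sigma$ glues to a symplectic form $\sigma_t$ on $\kx_t$. The maps $\exp(t\theta_i)$ glue to a diffeomorphism $X\to\kx_t$, under which $\sigma_t$ pulls back to $\sigma+t\pi^\ast\omega$. So, under parallel transport,
\begin{equation}\label{eqn:period}
[\sigma_t]=\sigma+tf.
\end{equation}
Every $\kx_t$ is K\"ahler, and hence hyperk\"ahler, by Soldatenkov--Verbitsky \cite{SV} and Abasheva \cite{Ab}.

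The following lemma is the analogue of the identification of the Noether--Lefschetz locus with the Brauer group in \cite[\S2.3]{HuyBr}; see also \cite{AR}.

\begin{lem}\label{lem:NL}
For $t\in\CC$ the following are equivalent: {\rm (a)} $\alpha_t$ is torsion; {\rm (b)} $\kx_t$ is projective; {\rm (c)} $t=(\sigma.a)$ for some $a\in T(X)$.
\end{lem}

\begin{proof}
If $\alpha_t$ is torsion, then $\kx_t$ is Moishezon by Lemma \ref{lem:alg}. Being K\"ahler, it is projective.

If $h$ is ample on $\kx_t$, then $(h.f)\neq0$ and $(h.\sigma+tf)=0$. Hence $t=-(\sigma.h)/(f.h)$, and we may replace $h$ by its component in $T(X)$. This proves (b) $\Rightarrow$ (c).

The sets defined by (a) and (c) are $\QQ$-subspaces of $\CC$. The first is spanned by the image of $H^1(B,\Gamma)$, and the second has dimension $r=\dim T(X)$. So it suffices to show that the first has dimension at least $r$.

Fix an ample line bundle $L$. Contracting $v_\xi$ with ${\rm c}_1(L)$ defines a map $\lambda\colon\Omega_B\to R^1\pi_\ast\ko_X$. After scaling by a constant, its restriction to $B^\circ$ is the differential of the isogeny $P^\circ\to{\rm Pic}^0$, $p\mapsto p^\ast L\otimes L^{-1}$. Since $R^1\pi_\ast\ko_X\simeq\Omega_B$ and $\Omega_{\PP^n}$ is simple, $\lambda$ is an isomorphism. If $d$ is the degree of the isogeny, then $d\cdot\lambda^{-1}$ maps $R^1\pi_\ast\ZZ$ into $\Gamma$ over $B^\circ$. As $\Gamma$ is closed, this holds over $B$. We are reduced to showing that the image of
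$$H^1(B,R^1\pi_\ast\QQ)\to H^1(B,R^1\pi_\ast\ko_X)$$
has dimension at least $r$.

For any $b\in B$, the kernel of $H^2(X,\QQ)\to H^2(X_b,\QQ)$ equals the kernel of the pull-back to a resolution of the reduced fibre \cite[8.2.7]{Del}. Its complexification contains $\sigma$, so it contains $T(X)$. Thus the Leray spectral sequence associates with each $a\in T(X)$ a class in $H^1(B,R^1\pi_\ast\QQ)$. Since $H^2(B,\ko_B)=0$, its image in $H^1(B,R^1\pi_\ast\ko_X)$ vanishes only if $a^{0,2}=0$, that is, only if $a=0$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:twist}} (ii).
Let $t=(\sigma.a)$ with $a\in T(X)$. By Lemma \ref{lem:NL} and part (i), there is a Frobenius isomorphism $\varphi\colon\h(X)\simeq\h(\kx_t)$ with $\varphi(\sigma)=\sigma'$. By (\ref{eqn:Cartan}), the holomorphic form $\sigma'-\sigma_t$ is locally pulled back from $B$. It is thus a degenerate multiple of $\sigma_t$, and so it is zero.

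Now (\ref{eqn:period}) shows that $\varphi$ and $x\mapsto x+(x.a)f$ agree on $\sigma$. Both maps are rational, and $T(X)$ is the smallest rational subspace whose complexification contains $\sigma$. Hence they agree on $T(X)$.\qed

\section{Chains of Brauer families}\label{sec:chains}
We now pass from one Brauer family to another by changing the fibration. The same device appears, for other purposes, in \cite{Gong}.

\subsection{}\label{sec:facts} Fix a connected component $\gM$ of the moduli space of hyperk\"ahler manifolds marked by a lattice $\Lambda$. Put $V=\Lambda\otimes\QQ$, and let $\Mon\subset{\rm O}(\Lambda)$ be the stabilizer of $\gM$. We use the following results.

\smallskip\noindent
(A) The period map on $\gM$ is a surjective local isomorphism. A manifold is projective if and only if it has a rational $(1,1)$-class of positive square \cite{HuyInv}. The group $\Mon$ has finite index in ${\rm O}(\Lambda)$ \cite{VerbTor}.

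\smallskip\noindent
(B) Let $(Y,\nu),(Y',\nu')\in\gM$ be projective with the same period. Then $\nu'^{-1}\circ\nu$ is the action of a birational map, composed with a product of reflections in prime exceptional divisors \cite[Thm.\ 1.6]{MarkSur}. These reflections are monodromy operators and act trivially on $T(Y')$.

\smallskip\noindent
(C) A birational map between projective hyperk\"ahler manifolds induces a Frobenius isomorphism, which acts on the transcendental lattice as the birational map does. This is the theorem of Rie{\ss} \cite{Riess}, cf.\ \cite{FTV}. Her correspondence is a specialization of graphs of isomorphisms, and all required identities specialize with it.

\smallskip\noindent
(D) Suppose that a primitive isotropic class $f$ defines a Lagrangian fibration on one member of a connected family of pairs $(Y,f)$. Then on every member for which $f$ lies in the closure of the birational K\"ahler cone, $f$ defines a Lagrangian fibration on a birational hyperk\"ahler model \cite[Thm.\ 1.2]{MatIso}.

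\smallskip
Call an isotropic line $\ell\subset V$ \emph{Lagrangian} if it contains the class of a Lagrangian fibration of some member of $\gM$. The set of Lagrangian lines is invariant under $\Mon$.

\begin{lem}\label{lem:lines}
Let $\ell$ be a Lagrangian line. Every projective period orthogonal to $\ell$ is the period of a member of $\gM$ that has a Lagrangian fibration with class in $\ell$.
\end{lem}

\begin{proof}
The periods orthogonal to $\ell$ form two connected components, which are exchanged by complex conjugation. Passing to the conjugate complex structure preserves $\gM$, as one sees on a twistor line, and it preserves the existence of a fibration with class in $\ell$. So each component contains the period of a member with such a fibration.

Fix one component. Its very general point has Picard group of rank one, spanned by an isotropic class. Over such a point, the K\"ahler cone is the positive cone, and the fibre of the period map is a single point \cite[Thm.\ 2.2]{MarkSur}. Hence the preimage of the component in $\gM$ is connected. Let $f\in\ell$ be the primitive class that lies in the closure of the positive cone on this preimage.

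Let $(Y,\nu)$ have the given period, and fix an ample class $h$ on $Y$. If $(f.D)<0$ for a prime exceptional divisor $D$, then the reflection in $D$ decreases the positive integer $(f.h)$. After changing $\nu$ by finitely many such reflections, we may assume $(f.D)\geq0$ for all $D$. Then $f$ lies in the closure of the birational K\"ahler cone \cite[\S5]{MarkSur}, and (D) applies.
\end{proof}

\subsection{} Fix the transcendental lattice $T$ of a projective member of $\gM$, with its Hodge structure. An isometric embedding $j\colon T\to V$ defines a period $j(\sigma)$. By (A), there is a marked manifold $X_j\in\gM$ with this period. It is projective, and its transcendental lattice is $j(T)$.

Write $j\sim j'$ if the Hodge isometry $j'\circ j^{-1}\colon T(X_j)\to T(X_{j'})$ is induced by a Frobenius isomorphism. By (B) and (C), this does not depend on the choice of $X_j$ and $X_{j'}$. It is an equivalence relation, and a change of marking shows that $j\sim\gamma j$ for all $\gamma\in\Mon$.

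For an isotropic $f\in V$ and $a\in f^\perp$, consider the Eichler transvection
$$E(f,a)\colon x\mapsto x+(x.a)f-(x.f)a-\tfrac12(a.a)(x.f)f.$$
It is an isometry of $V$. It satisfies $E(f,a)^k=E(f,ka)$ and $gE(f,a)g^{-1}=E(gf,ga)$ for $g\in{\rm O}(V)$. If $f\perp j(T)$, then it acts on $j(T)$ by $x\mapsto x+(x.a)f$, which depends only on the component of $a$ in $j(T)$. Thus Lemma \ref{lem:lines} and Theorem \ref{thm:twist} (ii) give
\begin{equation}\label{eqn:move}
j\sim E(f,a)\,j\quad\text{ if $\QQ f$ is Lagrangian and orthogonal to $j(T)$.}
\end{equation}

A triangle of three such moves produces a reflection. The underlying identity between transvections is classical, cf.\ \cite{GHS}. What has to be arranged is that all three lines are Lagrangian.

\begin{lem}\label{lem:refl}
Let $U\subset V$ be a hyperbolic plane whose two isotropic lines are Lagrangian, and assume $j(T)\subset U^\perp$. Then $j\sim gj$ for all $g\in{\rm O}(U^\perp)$.
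\end{lem}

\begin{proof}
By the Cartan--Dieudonn\'e theorem, we may assume that $g$ is the reflection in a vector $a\in U^\perp$ with $d=(a.a)/2\neq0$. Choose isotropic $f,f'\in U$ with $(f.f')=1$. Replacing $a$ by a multiple does not change $g$. Since $\Mon$ has finite index, we may therefore assume that $A=E(f,a)\in\Mon$. Put $C=E(f',a/d)$. Then
$$Af=f,\qquad Aa=a+2df,\qquad Af'=f'-a-df,$$
$$Cf'=f',\qquad Ca=a+2f',\qquad Cf=f-a/d-f'/d,$$
and both maps fix $\langle f,f',a\rangle^\perp$ pointwise. One finds
$$ACf=-f'/d\quad\text{ and }\quad ACA\,a=-a.$$
In particular, $ACA$ restricts to $g$ on $U^\perp$.

The lines spanned by $f$, $Af'$, and $ACf$ are Lagrangian, the second one because $A\in\Mon$. They are orthogonal to $j(T)$, $Aj(T)$, and $ACj(T)$, respectively. Three applications of (\ref{eqn:move}) now yield
$$j\sim Aj\sim E(Af',Aa/d)\,Aj=ACj\sim E(ACf,ACa)\,ACj=ACAj=gj.\qedhere$$
\end{proof}

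\noindent{\it Proof of Theorem \ref{thm:main}.}
Let $\psi\colon T=T(X)\to T(X')$ be a Hodge isometry. Choose markings $\nu$ and $\nu'$ that place $X$ and $X'$ in the same component $\gM$. Put $j=\nu|_T$ and $j'=\nu'\circ\psi$. We must show $j\sim j'$.

Since $X$ and $X'$ are fibred, there are Lagrangian lines $\ell\perp j(T)$ and $\ell'\perp j'(T)$. Moreover, $b_2\geq4$. By Borel's density theorem, the Zariski closure of $\Mon$ contains ${\rm SO}(V)$, so the orbit of $\ell'$ spans $V$. Replacing $(j',\ell')$ by $(\gamma j',\gamma\ell')$ for a suitable $\gamma\in\Mon$, we may assume that $U=\ell\oplus\ell'$ is a hyperbolic plane. Choose $f\in\ell$ and $f'\in\ell'$ with $(f.f')=1$.

The form on $j(T)$ is non-degenerate, so there is $a\in j(T)$ with $(x.a)=-(x.f')$ for all $x\in j(T)$. Then $j_1=E(f,a)j$ takes values in $U^\perp$, and $j\sim j_1$ by (\ref{eqn:move}). Exchanging the roles of $f$ and $f'$, we find $j_1'\sim j'$ with values in $U^\perp$. By Witt's theorem, $j_1'=gj_1$ for some $g\in{\rm O}(U^\perp)$. Lemma \ref{lem:refl} gives $j_1\sim j_1'$.

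Conversely, a Frobenius isomorphism $\varphi$ induces an isomorphism of Hodge structures on $H^2$ that preserves $\int x^{2n}$. The Fujiki constants of $X$ and $X'$ are equal, so $\varphi$ preserves the Beauville--Bogomolov form up to sign. The sign is positive, because $(\sigma.\bar\sigma)>0$ on both sides.\qed

\smallskip
The proof connects $X$ and $X'$, up to birational maps, by at most $3b_2-4$ Brauer families. Each of them meets the next one in a point of its Noether--Lefschetz locus.

\subsection{} We finish with the applications. If $X$ and $X'$ are deformation equivalent and $T(X)\simeq T(X')$ is an isometry, then $\NS(X)\simeq\NS(X')$ by Witt cancellation. So, in the known types, $X'$ is fibred as soon as $X$ is.

\medskip\noindent{\it Proof of Corollary \ref{cor:Orlov}.}
In each known type, $n$ or $b_2$ is odd. Under this assumption, Taelman \cite[\S4]{Tael} associates with an equivalence between deformation equivalent manifolds a Hodge isometry of their rational extended Mukai lattices. These are obtained from $H^2$ by adding an algebraic hyperbolic plane. The isometry thus restricts to a Hodge isometry $T(X)\simeq T(X')$, and Theorem \ref{thm:main} applies.\qed

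\medskip\noindent{\it Proof of Corollary \ref{cor:known}.}
Let $U$ denote the hyperbolic plane. In the Kummer case, $\Lambda=U^{\oplus3}\oplus\langle-2n-2\rangle$. The isotropic space $\NS(X)$ represents $-2n-2$, so Witt's theorem embeds $T(X)$ into $U^{\oplus3}\otimes\QQ$. The period map for two-dimensional tori is surjective. Hence there is a torus $A$ with $T(A)\simeq T(X)$, and $A$ is projective since $T(A)$ has only two positive directions. Theorem \ref{thm:main} now applies to $X$ and $K_n(A)$. The argument for $S^{[n]}$ is the same, with $2-2n$ in place of $-2n-2$.

Multiplicative Chow--K\"unneth decompositions exist for $K_n(A)$ by \cite{FTV} and for $S^{[n]}$ by \cite{Vial}. The Beauville--Voisin conjecture holds for $K_n(A)$ by \cite{Fu}. A Frobenius isomorphism transports both properties. This proves (i) and (ii).

For OG10, we have $\Lambda=U\oplus W$ with $W=U^{\oplus2}\oplus E_8(-1)^{\oplus2}\oplus A_2(-1)$. Up to sign, $W$ is the primitive lattice of a cubic fourfold. Since $\NS(X)$ contains a hyperbolic plane, $T(X)$ embeds into $W\otimes\QQ$. By \cite{Laza,Loo}, the resulting period is that of a smooth cubic fourfold if the negative definite lattice $N=W\cap T(X)^\perp$ has no vector of square $-2$ or $-6$.

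This can be arranged by passing to a neighbouring lattice. Let $w_1,\dots,w_s\in N$ be the vectors of these squares. For a large prime $p$, choose $x\in W$ with
$$(x.x)\equiv0 \bmod 2p^2,\qquad (x.w_i)\not\equiv0\bmod p,\qquad x\notin N+pW.$$
This is possible, because for large $p$ the quadric over $\mathbb F_p$ is not covered by $s+1$ hyperplanes. The lattice
$$W'=\{w\in W\mid (w.x)\equiv0\bmod p\}+\ZZ\cdot x/p$$
belongs to the genus of $W$, and so it is isometric to $W$ \cite{Nik}. Its intersection with $N\otimes\QQ$ is $\{w\in N\mid(w.x)\equiv0\bmod p\}$, which contains none of the $w_i$. Thus $T(X)$ is, up to sign and Tate twist, the transcendental lattice of a smooth cubic fourfold $Y$.

Let $\widetilde M$ be the symplectic resolution of a ten-dimensional moduli space of semistable objects in the Kuznetsov component of $Y$, with Mukai vector twice a class of square two. By \cite{LPZ}, it is of type OG10 and $T(\widetilde M)\simeq T(X)$. By \cite{FFZ}, assertion (iii) holds for $\widetilde M$. Theorem \ref{thm:main} gives $\h(X)\simeq\h(\widetilde M)$.\qed

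\end{document}
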